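# The speed of a second class particle without integrability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a second class particle has an almost sure asymptotic speed in every irreducible finite-range exclusion process on $\mathbb Z$ with nonzero drift, from every initial configuration with asymptotic densities. In particular, the speed process exists for all these models. For Riemann initial data the same holds in a general class of attractive lattice gases with product invariant measures, with no convexity assumption on the flux. We also prove that, for general initial profiles, the second class particle in finite-range exclusion follows the characteristics and shocks of the hydrodynamic equation. The proofs use the multiscale argument of Aggarwal, Corwin and Ghosal, with both of its model-specific inputs replaced.

## 1. Introduction

### 1.1 Previous results

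Run two copies of an attractive conservative particle system with the same clocks, from configurations that differ by one particle. The discrepancy $X_t$ is the *second class particle*. In a rarefaction fan it is expected to choose a random characteristic and follow it forever, so that $X_t/t$ converges almost surely. The best known results are the following.

- **TASEP.** Ferrari and Kipnis [FK] proved convergence in law for product Riemann data, and Mountford and Guiol [MG] proved almost sure convergence. Ferrari, Martin and Pimentel [FMP] extended this to all configurations with asymptotic densities. Amir, Angel and Valkó [AAV] constructed the speed process. These almost sure results, and their analogues for related totally asymmetric models, use last passage percolation.
- **Other integrable models.** Aggarwal, Corwin and Ghosal [ACG] proved almost sure convergence for nearest-neighbour ASEP with step data. Drillick and Haunschmid-Sibitz [DH] did so for the stochastic six-vertex model with step data. For ASEP with general rarefaction data, Bufetov and Dordzhiev [BD] recently proved convergence in law.
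- **Non-integrable models.** Balázs and Nagy [BN] proved convergence in law for product Riemann data in a wide class of attractive systems.
- **Characteristics and shocks.** That the particle follows them was proved by Ferrari [F] and Rezakhanlou [R] for ASEP, in [R] also for a totally asymmetric zero-range process, and by Seppäläinen [S] for totally asymmetric nearest-neighbour $K$-exclusion.

To my knowledge, almost sure convergence in a fan was not known for any non-integrable model, for example for exclusion with jumps of sizes $1$ and $2$. Nor was it known for ASEP with general initial data.

### 1.2 Models

Fix integers $K\ge1$ and $R\ge2$. Configurations are $\eta\in\{0,\dots,K\}^{\mathbb Z}$. We are given finitely many maps $\Psi_\alpha$ from $\{0,\dots,K\}^R$ to itself, with rates $r_\alpha>0$. Let $\Psi_{\alpha,x}$ apply $\Psi_\alpha$ in the window $W_x=\{x+1,\dots,x+R\}$. Each $\Psi_{\alpha,x}$ is applied at the rings of its own Poisson clock of rate $r_\alpha$. The generator is
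$$L=\sum_xL_x,\qquad L_xF=\sum_\alpha r_\alpha(F\circ\Psi_{\alpha,x}-F).$$
All initial configurations are coupled through the same clocks. We always assume the following, for some constant $R_1$.

**(H1)** Each $\Psi_\alpha$ preserves the number of particles and the coordinatewise order.

**(H2)** For some strictly positive probability vector $\pi$ on $\{0,\dots,K\}$, the product of $\pi$ is invariant for the dynamics on every sufficiently large ring.

**(H3)** Two configurations that differ by moving one particle between sites $0$ and $1$ are joined by at most $R_1$ steps. Each step is a map $\Psi_{\alpha,x}$ with $W_x\subset[-R_1,R_1]$, run forwards or backwards.

For arbitrary initial data we also use:

**(H4)** If $\eta-\xi$ takes both signs in $W_0$, then some composition of at most $R_1$ maps with windows in $[-R_1,R_1]$ strictly decreases $\sum_{|x|\le R_1}|\eta(x)-\xi(x)|$.

For $u\in[0,K]$, let $\nu_u(k)\propto\pi(k)z^k$ be the tilt of $\pi$ with mean $u$; it is a point mass if $u\in\{0,K\}$. Its product, also written $\nu_u$, is invariant. Let $j_x(\eta)$ be the mean rate of net particle transport from $(-\infty,x]$ to $(x,\infty)$. The *flux* is $f(u)=\nu_u(j_0)$.

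**Example A: exclusion and misanthrope processes.** A particle jumps from $x$ to $y$ at rate $p(y-x)\,b(\eta(x),\eta(y))$. The kernel $p$ has finite support and is irreducible: for each $x\ne0$, either $x$ or $-x$ is a sum of elements of the support. The function $b(k,l)$ is nondecreasing in $k$, nonincreasing in $l$, and positive exactly when $k>0$ and $l<K$. We assume the conditions of [C], which give (H2):
$$b(k,l)-b(l,k)=b(k,0)-b(l,0),\qquad \pi(k+1)\pi(l)\,b(k+1,l)=\pi(k)\pi(l+1)\,b(l+1,k).$$
They hold for $b(k,l)=k(K-l)$ with $\pi$ binomial. In that case $f(u)=d\,u(K-u)$, where $d=\sum_x xp(x)$. Taking $K=1$ gives finite-range exclusion.

To obtain (H1), use the maps "move a particle from $x$ to $y$ if $b(\eta(x),\eta(y))\ge\theta$", where $\theta$ runs over the positive values of $b$. The lowest threshold moves a particle whenever this is possible, so (H3) follows by moving particles along a path joining $0$ and $1$. For (H4), join two discrepancies of opposite sign by a directed self-avoiding path, and push all particles on the path towards its end. The two configurations are then ordered on the path, so their distance has decreased.

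**Example B: $k$-step exclusion** [G]. Here $K=1$, and a particle jumps at rate $1$ to the first vacant site among the $k$ sites to its right. Hypotheses (H1)–(H3) hold. For $k=2$ the flux $u+u^2-2u^3$ is neither convex nor concave.

### 1.3 Results

Let $e_y$ be the configuration with a single particle, at $y$. If $\eta_0(y)<K$, then by (H1) the process started from $\eta_0+e_y$ has the form $\eta_t+e_{X_t}$. We write $\mathbb P^{\eta_0,y}$ for the law of the Markov process $(\eta_t,X_t)$.

Let $f[w,w']=(f(w')-f(w))/(w'-w)$, with $f[w,w]=f'(w)$. Fix $\lambda,\rho\in[0,K]$. With $w$ ranging over the closed interval between $\lambda$ and $\rho$, put
$$v_-=\min_w f[\lambda,w],\qquad v_+=\max_w f[\rho,w],\qquad g(v)=\begin{cases}\max_w\,(f(w)-vw)&\text{if }\lambda\ge\rho,\\ \min_w\,(f(w)-vw)&\text{if }\lambda<\rho.\end{cases}$$
Let $u_*(v)$ be an optimizer in the definition of $g(v)$. Then $u_*$ is monotone, $g'=-u_*$ a.e., and $u_*(x/t)$ is the entropy solution of the Riemann problem. Call $v\in(v_-,v_+)$ *regular* if the optimizer is unique and $f''(u_*(v))\ne0$.

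**Theorem 1 (strong law).** Assume (H1)–(H3), $X_0=0$, $\eta_0(0)<K$, and one of the following.

**(a)** The $\eta_0(x)$ are independent. For some $n_0$ they have law $\nu_\lambda$ for $x<-n_0$, have law $\nu_\rho$ for $x>n_0$, and are deterministic in between. The flux is arbitrary.

**(b)** (H4) holds, $f''$ has no zero in $[0,K]$, and $\eta_0$ is any deterministic configuration with
$$\frac1n\sum_{x=1}^n\eta_0(-x)\to\lambda,\qquad\frac1n\sum_{x=1}^n\eta_0(x)\to\rho.$$

Then $U=\lim_{t\to\infty}X_t/t$ exists almost surely and lies in $[v_-,v_+]$. There is $\kappa>0$, depending only on the model, such that $X_t=Ut+O(t^{1-\kappa})$ almost surely on the event that $U$ is regular.

Case (b) includes every irreducible finite-range exclusion process with $d\neq0$. For ASEP it upgrades the limit in [BD] to an almost sure one. Case (a) does the same for the limit in [BN], for bounded misanthrope processes with equilibrium marginals, including fans that contain shocks.

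**Corollary 2 (speed process).** Assume (H1)–(H3) and $K=1$. Start with a particle of class $n$ at each site $n$; its position $X_t(n)$ is the discrepancy between the processes started from $\mathbf 1_{x<n}$ and $\mathbf 1_{x\le n}$. Almost surely all the limits $U(n)=\lim X_t(n)/t$ exist, and they form a stationary ergodic sequence. With $\lambda=1$ and $\rho=0$, we have $\mathbb P(U(0)>v)=u_*(v)$ for a.e. $v$. For finite-range exclusion with $d>0$, $U(0)$ is uniform on $[-d,d]$.

**Theorem 3 (characteristics and shocks).** Consider a process of Example A for which $f''$ has no zero. Let $\eta_0^N$ be deterministic, with $\eta^N_0(0)<K$ and $N^{-1}\sum_x\eta^N_0(x)\delta_{x/N}\to u_0(x)\,dx$ vaguely, and let $X_0^N=0$. Let $u$ be the entropy solution of $\partial_tu+\partial_xf(u)=0$ with data $u_0$. Let $\mathcal C$ be the set of Lipschitz paths on $[0,1]$ with $x(0)=0$ and
$$x'(t)=f\big[u(x(t)-,t),\,u(x(t)+,t)\big]\quad\text{for a.e. }t.$$
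Then the uniform distance from $(X^N_{Nt}/N)_{t\in[0,1]}$ to $\mathcal C$ tends to $0$ in probability.

We do not treat unbounded occupation numbers or models without product invariant measures. No exponent below is optimized.

### 1.4 Method

The idea we take from [ACG] is that hydrodynamics with a polynomial error forces $X_t/t$ to change by a summable amount from one time scale to the next. In [ACG] the hydrodynamic error comes from exact formulas, and it is passed to a single particle by a nearest-neighbour coupling from [R]. Neither tool is available here. We proceed as follows.

1. In equilibrium, a speed error $\varepsilon$ over time $t$ has probability of order at most $e^{-c\varepsilon^4t}$ (Section 3).
2. From any initial state, at most times, events that are very unlikely in equilibrium given the block densities remain unlikely (Section 4).
3. Hence, wherever the block densities are within $\delta$ of $u$ on average, the particle moves at speed $f'(u)+O(\delta^{1/5})$ (Section 5).
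4. Inside the fan, the block densities converge at a polynomial rate (Section 6).

## 2. Preliminaries

Constants $c,C$ depend only on the model. In Sections 6 and 7 they may also depend on the initial data and on a fixed interval of speeds. Our class of models is closed under the reflection $x\mapsto-x$, which replaces $f$ by $-f$.

**Measures.** The measures $\nu_u$ increase stochastically in $u$. The functions $u\mapsto\nu_u(k)$, and hence $f$, are analytic on $[0,K]$; use $z$ as a parameter near $0$ and $1/z$ near $K$. Also
$$q_u:=\min_k\nu_u(k)\ge c\min(u,K-u)^K.$$

**Finite speed.** Influence travels only along time-ordered chains of rings with overlapping windows. The expected number of such chains of length $n$ from a given site in time $t$ is at most $(Ct)^n/n!$. Fix $M>3+\max|f'|$ so large that, in time $t$, influence travels distance $Mt/3$ from a given site with probability at most $Ce^{-t}$. This bound applies in particular to the motion of $X$.

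**Dirichlet forms.** Fix $u\in(0,K)$ and work in $L^2(\nu_u)$, on $\mathbb Z$ or on a large ring. Put
$$\mathcal D_x(F)=\tfrac12\sum_\alpha r_\alpha\|F\circ\Psi_{\alpha,x}-F\|^2,\qquad G_x(F)=\|F-\Pi_xF\|^2.$$
Here $\Pi_x$ is conditional expectation given $\eta(x)+\eta(x+1)$ and all other sites. Invariance gives $\langle F,LF\rangle=-\sum_x\mathcal D_x(F)$.

On a bounded window, configurations with the same number of particles have comparable weights, uniformly in $u$. Hence $\|F\circ\Psi_{\alpha,x}\|\le C\|F\|$, and (H3) with Cauchy–Schwarz gives
$$G_x(F)\le C\sum_{|y-x|\le C}\mathcal D_y(F).\tag{1}$$
Both bounds are uniform in $u$. The swap $\sigma_x$ of sites $x$ and $x+1$ preserves $\nu_u$ and fixes $\Pi_xF$, so
$$\|F\circ\sigma_x-F\|^2\le4G_x(F).\tag{2}$$

**Heights.** Let $h_0(0)=0$ and $h_t(x)-h_t(x-1)=\eta_t(x)$. As time passes, $h_t(x)$ decreases by the net number of particles moving from $(-\infty,x]$ to $(x,\infty)$. Interpolate $h_t$ linearly in $x$. In equilibrium, $\mathbb Eh_t(x)=ux-f(u)t$. By (H1), changing finitely many initial values changes $h_t(x)$ by a bounded amount, uniformly in $x$ and $t$.

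## 3. A tail bound in equilibrium

**Theorem 4.** Assume (H1)–(H3). For all $u\in(0,K)$, $\varepsilon\in(0,1]$ and $t\geq 0$,
$$\int_{\{\eta(0)<K\}}\mathbb P^{\eta,0}\big(|X_t-f'(u)t|\ge\varepsilon t\big)\,\nu_u(d\eta)\le C\varepsilon^{-3}q_u^{-1}e^{-c\varepsilon^4t}.$$
The constants do not depend on $u$.

Sharper tails are known for ASEP [LS]. Our proof is an exponentially weighted energy estimate in the spirit of Davies [Dv]. The weight is placed on the rightmost site on which a function depends.

*Proof.* Write $V=f'(u)$ and $\chi=\operatorname{Var}\eta(0)$. Let $F=F_t$ be the function $\eta\mapsto\mathbb E^\eta\eta_t(0)$, so that $\partial_tF=LF$. By finite speed, the oscillations of $F$ and $LF$ in coordinate $y$ decay faster than exponentially in $|y|$, locally uniformly in $t$. This justifies the sums and derivatives below.

Let $E_x$ be conditional expectation given the sites $\le x$, and let $Q_x=1-E_x$. Let $F=\sum_AF_A$ be the orthogonal Hoeffding decomposition over finite sets $A$. Thus $F_A$ depends on the sites of $A$ and has mean zero in each of them. For $a\in(0,1]$ put $w_x=e^{ax}$ and
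$$\mathcal N=\sum_{A\ne\emptyset}w_{\max A}\|F_A\|^2=(e^a-1)\sum_xw_x\|Q_xF\|^2,\qquad \mathcal G=\sum_xw_xG_x(F).$$
We will show that
$$\mathcal N'\le(-aV+Ca^{4/3})\,\mathcal N.\tag{3}$$

*Step 1: an energy inequality.* Put $I_x=(x-R,x+R]$ and $H_x=(E_{x+R}-E_{x-R})F$. Let $L^{(x)}=\sum_{x-R<y<x}L_y$ collect the windows that contain both $x$ and $x+1$. These windows lie in $I_x$. We have
$$\tfrac12\tfrac{d}{dt}\|Q_xF\|^2=-\sum_y\mathcal D_y(Q_xF)+\langle Q_xF,LE_xF\rangle.$$

In the first term, $\mathcal D_y(Q_xF)=\mathcal D_y(F)$ for $y\ge x$. For $x-R<y<x$, Jensen's inequality gives $\mathcal D_y(Q_xF)\ge\mathcal D_y(E_{x+R}Q_xF)=\mathcal D_y(Q_xH_x)$.

In the second term, windows in $(x,\infty)$ act trivially on $E_xF$. Windows in $(-\infty,x]$ produce functions orthogonal to $Q_xF$. Moreover $L^{(x)}E_{x-R}F=0$, and $L^{(x)}E_xF$ depends only on sites $\le x+R$. Therefore
$$\tfrac12\tfrac{d}{dt}\|Q_xF\|^2\le-\sum_{y\ge x}\mathcal D_y(F)+\mathcal B_x(H_x),$$
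where
$$\mathcal B_x(H)=\langle Q_xH,L^{(x)}E_xH\rangle-\sum_{x-R<y<x}\mathcal D_y(Q_xH).$$
The quadratic form $\mathcal B_x$ is bounded uniformly in $u$. Summing over $x$, and using $(e^a-1)\sum_{x\le y}w_x\ge w_y$ together with (1), we get
$$\mathcal N'\le-c\,\mathcal G+2(e^a-1)\sum_xw_x\mathcal B_x(H_x).\tag{4}$$

*Step 2: the form on linear functions.* Let $S^-$ and $S^+$ be the sums of $\eta(i)-u$ over $(x-R,x]$ and $(x,x+R]$, and let $S=S^-+S^+$. Since $L^{(x)}S^-=-j_x$,
$$\mathcal B_x(S)=-\operatorname{Cov}(S^+,j_x)-\beta,\qquad\text{where }\beta=\sum_{x-R<y<x}\mathcal D_y(S^+).$$
Apply $\langle\Sigma,L\Sigma\rangle=-\sum_y\mathcal D_y(\Sigma)$ to the centred number $\Sigma$ of particles in a long interval. This gives
$$\operatorname{Cov}(S^+,j_x)-\operatorname{Cov}(S^-,j_x)=-2\beta.$$
Hence $\mathcal B_x(S)=-\frac12\operatorname{Cov}(S,j_x)=-\frac12\chi V$. By independence, for any function $\phi$ of the sites $\le x-R$,
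$$\mathcal B_x(\phi S)=-\frac V{4R}\|\phi S\|^2.$$
Let $d_x$ be the $L^2$ distance from $H_x$ to the space of such products $\phi S$. Since $\mathcal B_x$ is bounded,
$$\mathcal B_x(H_x)\le-\frac V{4R}\|H_x\|^2+C\|H_x\|\,d_x.\tag{5}$$

*Step 3: $H_x$ is nearly linear.* We claim that for every integer $n\ge1$,
$$\sum_xw_xd_x^2\le C(\mathcal N/n+n\mathcal G).\tag{6}$$
The function $H_x$ is the sum of the $F_A$ with $\max A\in I_x$. Write $H_x=H_x'+H_x''$, where $H_x'$ collects the sets with $|A\cap I_x|=1$.

For a set contributing to $H_x''$, the two largest elements differ by less than $2R$. Given a nonempty $B$ with maximum $b$, put $\varphi_B(i)=\|F_{B\cup\{b+i\}}\|$ for $i\ge1$. For $1\le k<2R$,
$$\varphi_B(k)^2\le\frac2n\sum_{i=k}^{k+n-1}\varphi_B(i)^2+2n\sum_{i\ge k}\big(\varphi_B(i+1)-\varphi_B(i)\big)^2.$$
The swap $\sigma_y$ permutes Hoeffding components. So (2) gives
$$\sum_{B:\,\max B<y}\big(\|F_{B\cup\{y+1\}}\|-\|F_{B\cup\{y\}}\|\big)^2\le4G_y(F).$$
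Multiply the bound on $\varphi_B(k)^2$ by $w_{b+k}$, use $w_{b+k}\le w_{b+i}$, and sum over $B$ and $k$. The result is
$$\sum_xw_x\|H_x''\|^2\le C(\mathcal N/n+n\mathcal G).\tag{7}$$

Now condition on the sites $\le x-R$. Then $H_x'=\sum_{i\in I_x}\psi_i(\eta(i))$ with centred functions $\psi_i$. Let $\Gamma$ be the sum of the conditional forms $G_i(H_x')$ over the bonds inside $I_x$.

Suppose $z\le1$, so that $\nu_u(k)\asymp z^k$. For neighbours $i,i'\in I_x$ and $1\le k\le K$, compare the pair values $(k,0)$ and $(k-1,1)$:
$$z^k\big|\psi_i(k)-\psi_i(k-1)-\psi_{i'}(1)+\psi_{i'}(0)\big|^2\le C\Gamma.$$
Put $\phi=\psi_x(1)-\psi_x(0)$. Chaining the case $k=1$ along $I_x$ gives $z^k|\psi_i(k)-\psi_i(k-1)-\phi|^2\le C\Gamma$ for all $i$ and $k$. Consequently
$$\operatorname{Var}\big(\psi_i(\eta(i))-\phi\,\eta(i)\big)\le\sum_k\nu_u(k)\,|\psi_i(k)-\psi_i(0)-\phi k|^2\le C\Gamma.$$
For $z\ge1$, exchange the roles of particles and holes.

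Averaging over the conditioning gives $\|H_x'-\phi S\|^2\le C\sum_iG_i(H_x')$. For bonds inside $I_x$, Jensen's inequality gives $G_i(H_x)\le G_i(F)$, and so $G_i(H_x')\le2G_i(F)+2\|H_x''\|^2$. Together with (7), this proves (6).

*Step 4: conclusion.* We have $\sum_xw_x\|H_x\|^2=2R(1+O(a))\mathcal N$. By (4)–(6) and Cauchy–Schwarz,
$$\begin{aligned}\mathcal N'&\le-c\,\mathcal G+(-aV+Ca^2)\mathcal N+Ca\,\mathcal N^{1/2}(\mathcal N/n+n\mathcal G)^{1/2}\\&\le\big(-aV+Can^{-1/2}+Ca^2n\big)\mathcal N.\end{aligned}$$
Taking $n=\lceil a^{-2/3}\rceil$ proves (3). Since $\mathcal N(0)=\chi$, it follows that
$$\|Q_{y-1}F_t\|^2\le e^{-ay}\mathcal N(t)\le K^2\exp\big(-a(y+Vt)+Ca^{4/3}t\big).$$

If $\eta(y)<K$, then $\mathbb P^{\eta,y}(X_t=0)=F_t(\eta+e_y)-F_t(\eta)$. This difference is unchanged when $F_t$ is replaced by $Q_{y-1}F_t$. By translation invariance,
$$\int_{\{\eta(0)<K\}}\mathbb P^{\eta,0}(X_t=-y)\,\nu_u(d\eta)\le2q_u^{-1}\|Q_{y-1}F_t\|.$$
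Sum over $y\ge(\varepsilon-V)t$ and take $a=c_1\varepsilon^3$ with $c_1$ small. This bounds the lower tail. Reflection gives the upper tail. ∎

## 4. Local equilibrium from arbitrary initial data

Let $\nu^{\ell,n}$ be the product measure on $\ell\ge2$ sites, conditioned to have $n$ particles. It does not depend on the tilt. We need only crude bounds on it, and prove them directly.

**Lemma 5.** Let $w=n/\ell$.

**(i)** The density of $\nu^{\ell,n}$ with respect to $\nu_w$ is at most $\exp(C\sqrt\ell\log\ell)$. If $0<\delta\le1/4$ and $u\in[\delta,K-\delta]$, its density with respect to $\nu_u$ is at most
$$\exp\big(C\sqrt\ell\log\ell+C\ell\,|w-u|\log(1/\delta)\big).$$

**(ii)** There is $b_0\ge5$, depending only on the model, such that under $\nu^{\ell,n}$,
$$\operatorname{Ent}(F^2)\le\ell^{b_0}\sum_{x=1}^{\ell-1}G_x(F).$$

*Proof.* (i) The first claim is trivial for $w\in\{0,K\}$. Otherwise the tilt of $\nu_w$ satisfies $c/\ell\le z\le C\ell$. Adding or removing one particle shows that the $\nu_w$-probabilities of consecutive values of the total have ratio between $\ell^{-C}$ and $\ell^C$. By Chebyshev's inequality, some value within $C\sqrt\ell$ of $n$ has probability at least $c/\ell$. This proves the first claim.

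Since $\log(\nu_w(k)/\nu_u(k))$ is affine in $k$, the likelihood ratio of the two product measures on $\{\text{total}=n\}$ is $e^{\ell H(\nu_w|\nu_u)}$, where $H$ is one-site relative entropy. Now use
$$H(p|q)\le\|p-q\|_1\big(1+\log(1/\min q)\big)\qquad\text{and}\qquad\|\nu_w-\nu_u\|_1\le C|w-u|.$$

(ii) All atoms have mass at least $e^{-C\ell}$. On a finite space with smallest atom $p_*$ one has $\operatorname{Ent}(F^2)\le C\log(e/p_*)\operatorname{Var}F$ [DS, Appendix]. So it suffices to prove $\operatorname{Var}F\le\ell^C\mathcal E$, where $\mathcal E=\sum_xG_x(F)$.

Let $\bar F$ be the average of $F$ over permutations of the sites. Each permutation is a product of at most $\ell^2$ adjacent swaps. As in (2), this gives $\|F-\bar F\|^2\le4\ell^4\mathcal E$, and therefore $G_1(\bar F)\le C\ell^4\mathcal E$. It remains to show that $\operatorname{Var}\bar F\le\ell^CG_1(\bar F)$.

The function $\bar F$ depends only on the *type* $\tau$, defined by $\tau_k=\#\{x:\eta(x)\ge k\}$. Types are the integer points of the polytope
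$$\ell=\tau_0\ge\tau_1\ge\dots\ge\tau_{K+1}=0,\qquad \tau_1+\dots+\tau_K=n.$$
Their probabilities are
$$P(\tau)\propto\prod_{k=0}^K\frac{\pi(k)^{\tau_k-\tau_{k+1}}}{(\tau_k-\tau_{k+1})!}.$$
Extended by the Gamma function, $\log P$ is concave and $(C\log\ell)$-Lipschitz on the polytope.

Given types $\tau$ and $\tau'$, divide the segment between them into $\ell$ equal parts. Round each division point to a type, by rounding up the coordinates with the largest fractional parts and breaking ties in favour of the smaller index. Types at bounded distance are joined by boundedly many one-particle moves, as one sees by comparing their sorted configurations. We thus obtain a path of at most $C\ell$ one-particle moves from $\tau$ to $\tau'$, along which $P\ge\ell^{-C}\min(P(\tau),P(\tau'))$.

Consider one move $\tau^1\to\tau^2$. Given the type $\tau^1$, sites $1$ and $2$ carry the two values involved in the move with probability at least $\ell^{-2}$. Hence
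$$P(\tau^1)\big(\bar F(\tau^1)-\bar F(\tau^2)\big)^2\le C\ell^2G_1(\bar F).$$
Cauchy–Schwarz along the path gives $P(\tau)P(\tau')(\bar F(\tau)-\bar F(\tau'))^2\le\ell^CG_1(\bar F)$. Sum over the at most $(\ell+1)^{2K}$ pairs of types. ∎

From now on $N$ is large, and
$$\gamma=\frac1{4b_0}\le\frac1{20},\qquad\ell=\lfloor N^\gamma\rfloor,\qquad m=\lceil N^{3/4}\rceil.$$
Partition the line into blocks $(i\ell,(i+1)\ell]$. For real $x$, let $\bar\eta(x)$ be the mean occupation of the block containing $x$. Write $\nu(\cdot\mid\bar\eta)$ for the product over blocks of the measures $\nu^{\ell,n}$ with the given block totals.

The next lemma rests on the entropy production bound of [GPV].

**Lemma 6.** Let $A$ be an event depending on the sites in $[-6MN,6MN]$. Suppose $\nu(A\mid\bar\eta)\le e^{-\sqrt N}$ for every $\bar\eta$. Then, for every initial law,
$$\int_0^N\mathbb P(\eta_s\in A)\,ds\le CN^{3/4}.$$

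*Proof.* By finite speed, at a cost $Ce^{-N}$ in probability, we may work on the ring formed by the blocks that meet $[-7MN,7MN]$. Let $\mu_s$ be the law at time $s$, with density $\varphi_s$ relative to the product $\nu$ of $\pi$. We have
$$H(\mu_0|\nu)\le CN,\qquad \tfrac d{ds}H(\mu_s|\nu)\le-2\sum_x\mathcal D_x(\sqrt{\varphi_s}).$$
By (1), $\int_0^N\sum_xG_x(\sqrt{\varphi_s})\,ds\le CN$.

Let $\bar\mu_s=\int\nu(\cdot\mid\bar\eta)\,\mu_s(d\eta)$. Tensorization of entropy over the blocks and Lemma 5(ii) give $H(\mu_s|\bar\mu_s)\le\ell^{b_0}\sum_xG_x(\sqrt{\varphi_s})$. Hence $\int_0^NH(\mu_s|\bar\mu_s)\,ds\le CN^{5/4}$.

Since $\bar\mu_s(A)\le e^{-\sqrt N}$, the entropy inequality gives $\mu_s(A)\le N^{-1/2}(\log2+H(\mu_s|\bar\mu_s))$. Integrate over $s$. ∎

**Lemma 7 (current across a line).** Let $y(s)=y_0+vs$ with $|v|\le2M$, and suppose $|y(s)|\le4MN$ on $[t_1,t_2]\subset[0,N]$. For every initial law,
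$$\mathbb E\Big|h_{t_2}(y(t_2))-h_{t_1}(y(t_1))+\int_{t_1}^{t_2}\frac1m\int_0^m\big(f(\bar\eta_s)-v\bar\eta_s\big)(y(s)+r)\,dr\,ds\Big|\le CN\ell^{-1/5}.$$

*Proof.* In a block of density $w$, sum $j_x-f(w)$ over those $x$ for which $j_x$ depends only on that block. Under $\nu_w$, the bounded differences inequality shows that this sum exceeds $\ell^{4/5}$ in absolute value with probability at most $2e^{-c\ell^{3/5}}$. By Lemma 5(i), its mean under $\nu^{\ell,n}$ is $O(\ell^{4/5})$.

Let $A$ be the event that some interval $I\subset[-5MN,5MN]$ of $m$ sites satisfies
$$\Big|\sum_{x\in I}\big(j_x-f(\bar\eta(x))\big)\Big|>C_1m\ell^{-1/5}.$$
Terms near block boundaries or in incomplete blocks contribute $O(m/\ell+\ell)$. Under $\nu(\cdot\mid\bar\eta)$ the blocks are independent. So for $C_1$ large, Hoeffding's inequality gives
$$\nu(A\mid\bar\eta)\le CNe^{-cm\ell^{-7/5}}\le e^{-\sqrt N},$$
and Lemma 6 applies to $A$.

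Put $Y_s=m^{-1}\int_0^mh_s(y(s)+r)\,dr$. It differs from $h_s(y(s))$ by $O(m)$. Its martingale part has jumps $O(1/m)$ at rate $O(m)$, and so has variance $O(N/m)$. Its drift is bounded, and equals the average of $v\eta_s(x)-j_x(\eta_s)$ over $[y(s),y(s)+m]$ up to $O(1/m)$. Replacing $\eta_s$ by $\bar\eta_s$ in the first term costs $O(\ell/m)$. Off $A$, replacing $j_x$ by $f(\bar\eta_s(x))$ costs $O(\ell^{-1/5})$. Adding these errors proves the lemma. ∎

## 5. A local law for the second class particle

Given $T$, define
$$\Delta(\eta,y,u)=\frac1{4MT}\int_{|x-y|\le2MT}|\bar\eta(x)-u|\,dx.$$

**Proposition 8.** Let $N$ be a large integer, $N^{3/4}\le T\le N/2$, and $X_0=0$. For every initial law, the following two statements hold with probability at least $1-CN^{-1/8}$.

**(i)** $|X_t-X_s|\le M\max(|t-s|,N^{3/4})$ for all $s,t\le2N$.

**(ii)** For all $0\le t_1\le t_2\le N$ and all measurable $w:[t_1,t_2]\to[0,K]$,
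$$\Big|X_{t_2}-X_{t_1}-\int_{t_1}^{t_2}f'(w(s))\,ds\Big|\le C\int_{t_1}^{t_2}\Delta(\eta_s,X_s,w(s))^{1/5}\,ds+CT+CN\ell^{-1/15}.$$

*Proof.* Part (i) follows from finite speed and a union bound over integer times.

Let $\delta_0$ be a small constant. Call $(u,\delta)\in(N^{-1}\mathbb Z)^2$ *admissible* if $\ell^{-1/3}\le\delta\le\delta_0$ and $\delta\le u\le K-\delta$. For such a pair, $|y|\le MN$ and $\eta(y)<K$, put
$$P_{u,\delta}(\eta,y)=\mathbb P^{\eta,y}\big(|X_T-y-f'(u)T|\ge\delta^{1/5}T\big).$$
Let $B_{y,u,\delta}$ be the set of $\eta$ such that $\eta(y)<K$ and $P_{u,\delta}(\eta',y)>N^{-3}$ for every $\eta'$ agreeing with $\eta$ on $[y-MT,y+MT]$. This event depends only on that interval. Theorem 4 and Markov's inequality give
$$\nu_u(B_{y,u,\delta})\le N^Ce^{-c\delta^{4/5}T}.$$
If $\eta(y)<K$ and $\eta\notin B_{y,u,\delta}$, finite speed gives $P_{u,\delta}(\eta,y)\le2N^{-3}$.

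Define
$$A=\bigcup_{y,u,\delta}\Big(B_{y,u,\delta}\cap\{\Delta(\eta,y,u)\le2\delta\}\Big).$$
The condition $\Delta(\eta,y,u)\le2\delta$ depends only on $\bar\eta$. When it holds, Lemma 5(i) shows that on the blocks meeting $[y-MT,y+MT]$, the density of $\nu(\cdot\mid\bar\eta)$ with respect to $\nu_u$ is at most $\exp(CT\delta\log(1/\delta))$. Here we used $\ell^{-1/2}\log\ell\le\delta$.

Choose $\delta_0$ so that $C\delta\log(1/\delta)\le\frac c2\delta^{4/5}$ for $\delta\le\delta_0$. Since $\delta^{4/5}T\ge N^{2/3}$ and the union has $O(N^3)$ terms, we get $\nu(A\mid\bar\eta)\le e^{-\sqrt N}$. So Lemma 6 applies to $A$. Because the union runs over all $y$, we need no information about the environment seen from $X_s$.

Call $s\in[0,N]$ *bad* if some admissible pair satisfies both
$$\Delta(\eta_s,X_s,u)\le2\delta\qquad\text{and}\qquad|X_{s+T}-X_s-f'(u)T|\ge\delta^{1/5}T.$$
By the Markov property and a union bound over $O(N^2)$ pairs,
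$$\mathbb P(s\text{ is bad})\le\mathbb P(\eta_s\in A)+C/N.$$
Hence, with probability at least $1-CN^{-1/8}$, the bad times have measure at most $N^{7/8}$ and (i) holds. Work on this event.

Suppose $s$ is not bad, and let $w\in[0,K]$. Let $\delta$ be the least multiple of $1/N$ that is at least $\Delta(\eta_s,X_s,w)+\ell^{-1/3}$. If $\delta\le\delta_0$, choose an admissible $(u,\delta)$ with $|u-w|\le\delta$. Then $\Delta(\eta_s,X_s,u)\le2\delta$, and so
$$|X_{s+T}-X_s-f'(w)T|\le C\delta^{1/5}T.$$
If $\delta>\delta_0$, the same bound follows from (i).

Take $w=w(s)$, divide by $T$, and integrate over $s$. By (i), the bad times contribute $O(N^{7/8})$, and
$$T^{-1}\int_{t_1}^{t_2}(X_{s+T}-X_s)\,ds=X_{t_2}-X_{t_1}+O(T).$$
This proves (ii). ∎

Call a deterministic sequence of integers $N=N_k$ *sparse* if $N_k\ge2^k$. The process may depend on $N$. Write $u_N(x,t)=\bar\eta_{Nt}(Nx)$.

**Lemma 9.** Let $X_0=0$. Along a sparse sequence, almost surely, the paths $(X_{Nt}/N)_{t\in[0,1]}$ are relatively compact in the uniform norm, and every limit $x(\cdot)$ is $M$-Lipschitz. Moreover, suppose $u_N\to u$ in $L^2(O)$ for an open set $O\subset\mathbb R\times(0,1)$. If $(x(t_0),t_0)\in O$ is a continuity point of $u$, then $x'(t_0)=f'(u(x(t_0),t_0))$.

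*Proof.* By Borel–Cantelli, almost surely, for each $\theta\in\{\frac12,\frac14,\dots\}$ the conclusions of Proposition 8 hold with $T=\theta N$ for all large $N$. Part (i) gives the first claim.

Put $w=u(x(t_0),t_0)$. Given $\omega>0$, choose a neighbourhood of $(x(t_0),t_0)$ in $O$ on which $|u-w|\le\omega$. Take $t_1<t_2$ close to $t_0$ and $\theta$ small. Apply (ii) on $[Nt_1,Nt_2]$ with this constant $w$, use Hölder's inequality, and pass to the limit:
$$|x(t_2)-x(t_1)-f'(w)(t_2-t_1)|\le C\omega^{1/5}(t_2-t_1)+C\theta.$$
Let $\theta\to0$. Since $\omega$ was arbitrary, the claim follows. ∎

## 6. Effective hydrodynamics

With longer jumps the dynamics does not preserve the order of height functions. The next lemma shows that the failure is only logarithmic. It is a quantitative form of the macroscopic stability of Bramson and Mountford [BM], and uses their idea that nearby discrepancies of opposite sign tend to annihilate.

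**Lemma 10.** Assume (H4). For two coupled processes $\eta,\xi$, put $D_t=h^\eta_t-h^\xi_t$ and $D^*=\max_{|y|\le5MN}D_0(y)$. Then for $|x|\le4MN$,
$$\mathbb E\,(D_N(x)-D^*)_+\le C\log N.$$

*Proof.* Condition on the initial data. By finite speed we may assume that $\eta_0=\xi_0$ outside $(-5MN,5MN]$. Indeed, the exceptional event has probability at most $Ce^{-N}$, and the heights involved have second moments $O(N^2)$.

For $\theta\in(0,1]$ let
$$Z_t=\sum_x\big|e^{\theta D_t(x)}-e^{\theta D_t(x-1)}\big|.$$
Its mean is locally bounded in $t$, because there are finitely many discrepancies.

Call $y$ *mixed* if $\eta-\xi$ takes both signs in $W_y$. A ring in $W_y$ does not change $D(y)$ or $D(y+R)$. If $y$ is not mixed, then $D$ is monotone on $[y,y+R]$ before and after the ring, so $Z$ does not change. In general, the contribution of $W_y$ to $Z$ is
$$\theta e^{\theta D(y)}\Big(\sum_{x\in W_y}|\eta(x)-\xi(x)|+O(\theta)\Big).$$
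The distance inside the brackets cannot increase, because $|\Psi\eta-\Psi\xi|\le\Psi(\eta\vee\xi)-\Psi(\eta\wedge\xi)$ and $\Psi$ conserves particles.

Let $B_t=\sum_{y\text{ mixed}}\theta e^{\theta D_t(y)}$, so that $B_t\le CZ_t$. Let $A_t$ be the sum of $r_\alpha\theta e^{\theta D_t(y)}$ over the pairs $(\alpha,y)$ whose map would strictly decrease that distance. Then
$$\mathbb EZ_t\le Z_0+\int_0^t(C\theta\,\mathbb EB_s-\mathbb EA_s)\,ds.$$

Suppose $y$ is mixed at time $s$. With probability at least $c$, the rings during $[s,s+1]$ whose windows meet $y+[-R_1,R_1]$ are exactly the sequence provided by (H4). One of these rings then decreases the distance, at a level of $D$ within $C$ of $D_s(y)$. Each ring is counted for boundedly many $y$. Hence $\int_s^{s+1}\mathbb EA_r\,dr\ge c\,\mathbb EB_s$, with $c$ independent of $\theta$.

For a small fixed $\theta$ we conclude that
$$\mathbb EZ_t\le Z_0+C\theta\int_{(t-1)_+}^t\mathbb EB_s\,ds\le Z_0+\tfrac12\sup_{s\le t}\mathbb EZ_s.$$
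Therefore $\mathbb EZ_t\le2Z_0\le CNe^{\theta D^*}$. Finally, $e^{\theta\max D_t}\le e^{\theta D_0(-\infty)}+Z_t$, and Jensen's inequality finishes the proof. ∎

We need some facts about the Riemann problem. For $v\in(v_-,v_+)$ every optimizer lies strictly between $\lambda$ and $\rho$, so
$$f'(u_*(v))=v.\tag{8}$$
If $v_-<v_+$, then $f$ is analytic and not affine, so $f''$ has finitely many zeros. The optimizer is unique wherever $g$ is differentiable. Hence all but countably many $v\in(v_-,v_+)$ are regular.

Call a compact interval $J\subset[-2M,2M]$ *good* if $u_*$ is Lipschitz on $J$ and
$$|g(v)-f(w)+vw|\ge c\,(w-u_*(v))^2\tag{9}$$
for all $v\in J$ and all $w$ between $\lambda$ and $\rho$. By compactness and the implicit function theorem, every regular speed has a good neighbourhood inside $(v_-,v_+)$. Intervals disjoint from $[v_-,v_+]$ are also good. For example, if $v>v_+$, then $u_*(v)=\rho$ and the left side of (9) equals $|w-\rho|\,(v-f[\rho,w])$.

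**Proposition 11.** In case (a) of Theorem 1, for $|v|\le2M$,
$$\mathbb E|h_N(vN)+Ng(v)|\le CN\ell^{-1/5}.\tag{10}$$
For every good $J$ in case (a), and for every good $J\subset(v_-,v_+)$ in case (b),
$$\mathbb E\int_0^N\int_{sJ}\big(\bar\eta_s(x)-u_*(x/s)\big)^2\,dx\,ds\le CN^2\ell^{-1/5}.\tag{11}$$

*Proof.* By reflection, assume $\lambda\ge\rho$. In case (b) there is nothing to prove unless $\lambda>\rho$ and $f''<0$, so assume this as well. Fix $v$, with $v\in J$ in case (b), and put $u=u_*(v)$. Let $\xi$ be stationary with law $\nu_u$, so that $\mathbb Eh^\xi_N(vN)=-Ng(v)$. We first show that
$$\mathbb Eh_N(vN)\le-Ng(v)+C\sqrt N.\tag{12}$$

*Case (a).* After changing finitely many sites, we can couple the initial data so that $\eta_0\ge\xi_0$ on $x\le0$ and $\eta_0\le\xi_0$ on $x>0$. Let $\zeta_0=\eta_0\vee\xi_0$. The functions $h^\zeta_t-h^\eta_t$ and $h^\zeta_t-h^\xi_t$ are nondecreasing in $x$. The first vanishes far to the left, and the second vanishes far to the right. Hence $h^\eta_t\le h^\zeta_t\le h^\xi_t$, which gives (12).

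*Case (b).* Here $u$ stays in a compact subset of $(\rho,\lambda)$. The existence of the two densities therefore implies $h_0(y)\le uy+C$ for all $y$; no rate of convergence is needed. So $\mathbb ED^*\le C\sqrt N$ in Lemma 10, and (12) follows.

Now put $I=[\rho,\lambda]$ in case (a) and $I=[0,K]$ in case (b). Let $\Phi_v(w)=g(v)-f(w)+vw$. Then $\Phi_v\ge0$ on $I$, and (9) holds on all of $I$ for $v\in J$. In case (b) both facts follow from (8) and $f''<0$.

We also have
$$\mathbb E\operatorname{dist}(\bar\eta_s(x),I)\le C\ell^{-1/2}.\tag{13}$$
This is trivial in case (b). In case (a) it holds because, up to finitely many particles, $\eta_s$ lies between stationary processes of densities $\rho$ and $\lambda$.

Lemma 7 along the ray $y(s)=vs$ gives
$$\mathbb E\Big|h_N(vN)+Ng(v)-\int_0^N\frac1m\int_0^m\Phi_v(\bar\eta_s(vs+r))\,dr\,ds\Big|\le CN\ell^{-1/5}.$$
By (13), the negative part of the integrand has mean $O(\ell^{-1/2})$. Together with (12), this yields
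$$\mathbb E\int_0^N\frac1m\int_0^m\big|\Phi_v(\bar\eta_s(vs+r))\big|\,dr\,ds\le CN\ell^{-1/5}.$$
This proves (10).

By (9) and (13), the same bound holds with the integrand $(\bar\eta_s(vs+r)-u_*(v))^2$, uniformly in $v\in J$. Integrate over $v$ and substitute $x=vs$, so that $dx\le N\,dv$. Since $u_*$ is bounded and monotone, removing the shift by $r$ costs $O(mN)$. This proves (11). ∎

Outside the fan we only need convergence without a rate.

**Lemma 12.** Suppose $f''$ has no zero. Let $O\subset(-4M,4M)\times(0,1)$ be open, and let $\mathfrak h$ be Lipschitz with $\partial_t\mathfrak h+f(\partial_x\mathfrak h)=0$ a.e. in $O$. Suppose that, along a sparse sequence, $N^{-1}h_{Nt}(Nx)\to\mathfrak h(x,t)$ almost surely at each rational point of $O$. Then almost surely $u_N\to u:=\partial_x\mathfrak h$ in $L^2(O)$.

*Proof.* The rescaled heights are Lipschitz in space. By Poisson tail bounds, they are almost surely asymptotically Lipschitz in time at each rational $x$. So they converge locally uniformly, and $u_N\to u$ weakly.

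Apply Lemma 7 with $v=0$, integrate over $y_0$, and use Borel–Cantelli. On every closed rational rectangle in $O$ we obtain
$$\iint f(u_N)\to-\iint\partial_t\mathfrak h=\iint f(u).$$
Thus $f(u_N)\to f(u)$ weakly as well. Hence the integral over $O$ of $f(u_N)-f(u)-f'(u)(u_N-u)$ tends to $0$. This function has constant sign, and its absolute value is at least $c(u_N-u)^2$. ∎

## 7. Proofs of the main results

### Proof of Theorem 1

Let $N$ run through the powers of $2$.

*Step 1: regular speeds trap the particle.* This step is the multiscale argument of [ACG]. Let $v$ be regular, and choose a good interval $J=[v-3r,v+3r]\subset(v_-,v_+)$ with $r>0$. Take $T=N\ell^{-1/40}$.

By (11), Cauchy–Schwarz and Markov's inequality, the bound
$$\int_0^N\int_{sJ}|\bar\eta_s(x)-u_*(x/s)|\,dx\,ds\le N^2\ell^{-1/20}\tag{14}$$
fails with probability at most $C\ell^{-1/20}$. So almost surely both (14) and the conclusions of Proposition 8 hold for all large $N$.

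Suppose $N/2\le t_1\le t_2\le N$ and $|X_s/s-v|\le2r$ for $s\in[t_1,t_2)$. Put $w(s)=u_*(X_s/s)$. For large $N$, the interval $[X_s-2MT,X_s+2MT]$ lies in $sJ$. By (14) and the Lipschitz property of $u_*$,
$$\int_{t_1}^{t_2}\Delta(\eta_s,X_s,w(s))\,ds\le\frac{CN^2\ell^{-1/20}}T+CT\le CN\ell^{-1/40}.$$
By (8), $f'(w(s))=X_s/s$. Proposition 8 and Hölder's inequality now give
$$\Big|X_t-X_{t_1}-\int_{t_1}^t\frac{X_s}s\,ds\Big|\le CN\ell^{-1/200}\qquad\text{for }t_1\le t\le t_2.$$
Apply Gronwall's lemma to $X_t-tX_{t_1}/t_1$. With $\kappa=\gamma/200$, we get
$$\Big|\frac{X_t}t-\frac{X_{t_1}}{t_1}\Big|\le CN^{-\kappa}\qquad\text{for }t_1\le t\le t_2.\tag{15}$$

These errors are summable over dyadic $N$. Suppose $|X_{t_0}/t_0-v|\le r$ at a sufficiently large time $t_0$. Sum (15) over the dyadic intervals up to and including the first exit of $X_t/t$ from $[v-2r,v+2r]$. The total change is at most $Ct_0^{-\kappa}<r$, so no exit occurs. Then (15) holds on all later scales, and $X_t/t$ converges with error $O(t^{-\kappa})$.

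Countably many intervals $(v-r,v+r)$ cover the regular speeds. Almost surely the conclusion holds for all of them at once.

*Step 2: the particle stays in the fan.* Let $O=\{(x,t):0<t<1,\ v_+t<x<2Mt\}$. We claim that almost surely $u_N\to\rho$ in $L^2(O)$.

In case (a), this follows from (11) and Borel–Cantelli, by exhausting $(v_+,2M]$ with compact intervals.

In case (b), couple $\eta$ with a process $\zeta$ as in case (a) having the same $\lambda$ and $\rho$. Almost surely the initial heights differ by $o(N)$ on $[-5MN,5MN]$. Apply Lemma 10 in both directions, apply (10) to $\zeta$, and use Borel–Cantelli. At each rational point of $O$ we obtain
$$N^{-1}h_{Nt}(Nx)\to-t\,g(x/t)=\rho x-f(\rho)t.$$
Lemma 12 then gives the claim.

By Lemma 9, every limit path starts at $0$, is $M$-Lipschitz, and satisfies $x'(t)=f'(\rho)\le v_+$ whenever $x(t)>v_+t$ and $t<1$. Hence $x(t)\le v_+t$ on $[0,1]$. Every large time lies in $[N/2,N]$ for some dyadic $N$, so $\limsup X_t/t\le v_+$. By reflection, $\liminf X_t/t\ge v_-$.

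*Step 3: convergence.* Suppose $\liminf X_t/t<\limsup X_t/t$. By Step 2, some regular speed lies strictly between these two numbers. The jumps of $X_t/t$ are $O(1/t)$, so $X_t/t$ visits every neighbourhood of that speed at arbitrarily large times. Step 1 then shows that $X_t/t$ converges, a contradiction.

Thus $U$ exists and lies in $[v_-,v_+]$. When $U$ is regular, Step 1 also gives the stated rate. ∎

### Proof of Corollary 2

The limits exist by Theorem 1(a) and translation invariance. The sequence $(U(n))$ is a translation-equivariant function of the i.i.d. clocks, so it is stationary and ergodic.

For the marginal we use the shift argument of [FK]. Let $\eta_0=\mathbf 1_{x<0}$. Then $\eta_0+e_0$ is the translate of $\eta_0$ by one site, so
$$\mathbb P(X_t=x)=\mathbb E\eta_t(x-1)-\mathbb E\eta_t(x).$$
Summing over $x>y$ gives $\mathbb P(X_t>y)=\mathbb E\eta_t(y)$. Now sum over $y\in[v_1t,v_2t]$, divide by $t$, and use (10). For $-2M\le v_1<v_2\le2M$ we get
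$$\int_{v_1}^{v_2}\mathbb P(U(0)>v)\,dv=g(v_1)-g(v_2)=\int_{v_1}^{v_2}u_*(v)\,dv.$$
For $f(u)=d\,u(1-u)$ with $d>0$, we have $u_*(v)=(1-v/d)/2$ on $[-d,d]$. This is the uniform law. ∎

### Proof of Theorem 3

We use two published results.

- **Hydrodynamics** [BGRS, Theorem 2.2]. Under the hypotheses of the theorem, for each $t$ the measure $N^{-1}\sum_x\eta^N_{Nt}(x)\delta_{x/N}$ converges vaguely in probability to $u(x,t)\,dx$.
- **Structure of entropy solutions** [Da, Chapter 11]. If $f''$ has no zero, then $u(\cdot,t)$ has one-sided limits for $t>0$. A representative of $u$ is continuous at every point of $\{t>0\}$ outside countably many Lipschitz shock curves. Along each such curve $y(\cdot)$, we have $y'=f[u(y-,t),u(y+,t)]$ for a.e. $t$.

By finite speed, for both the particle system and the equation, we may set $\eta^N_0=0$ outside $[-3MN,3MN]$ and $u_0=0$ outside $[-3M,3M]$. Then, in probability,
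$$N^{-1}h_{Nt}(Nx)\to\mathfrak h(x,t)=\int_{-\infty}^xu(y,t)\,dy-\int_{-\infty}^0u_0(y)\,dy.$$
The function $\mathfrak h$ is Lipschitz and satisfies $\partial_t\mathfrak h+f(\partial_x\mathfrak h)=0$ a.e.

Every subsequence has a sparse subsequence along which this convergence is almost sure at all rational points. Work along such a subsequence. By Lemmas 12 and 9, almost surely the rescaled paths are relatively compact, and each limit satisfies $x'(t)=f'(u(x(t),t))$ whenever $0<t<1$ and $(x(t),t)$ is not on a shock curve.

On the set of times where $x(\cdot)$ coincides with a given shock curve, the two Lipschitz functions have the same derivative almost everywhere. There are only countably many shock curves, so every limit path belongs to $\mathcal C$. The distance to $\mathcal C$ therefore tends to $0$ almost surely along the sparse subsequence. Hence it tends to $0$ in probability along the full sequence. ∎
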